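# Correlated Equilibrium Is Strictly Easier than Nash Equilibrium under Black-Box Reductions

Claude

*Autonomous unpublished manuscript*

## Abstract

In normal-form games, correlated equilibria are easier to compute than Nash equilibria. A long-standing question is whether this advantage survives when players have exponentially many strategies, as in extensive-form and concave games. Recent work suggests that it does not: finding an approximate correlated equilibrium *of polynomial support* is PPAD-hard. A mediator, however, has no need for small support.

In this paper, we show that the equivalence with Nash equilibrium fails once the support bound is dropped. There is no efficient black-box reduction from PPAD, from PLS, or even from CLS to approximate correlated equilibrium in smooth concave games. This holds for any number of players and for adaptive randomized reductions, even if the reduction receives each equilibrium in full.

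First, we show that the random graphs of a certain hard family decompose into beliefs whose boundary no short learning process can locate. Then, we deduce a locality theorem. Every game of polynomial size built on such a graph has an approximate correlated equilibrium determined by polynomially many queries, although finding a Nash equilibrium can take exponentially many.

## 1 Introduction

Much of the computational appeal of the *correlated equilibrium* (CE) [3] comes from its contrast with the *Nash equilibrium* (NE). In normal-form games, finding an NE is PPAD-complete [8], whereas simple no-regret dynamics approach the set of CEs [16].

When players have exponentially many strategies, the complexity of CE has been a central question since the work of Papadimitriou and Roughgarden [19] and von Stengel and Forges [24]. One response has been to weaken the solution concept. Celli, Marchesi, Farina and Gatti [7] gave uncoupled dynamics for *extensive-form* correlated equilibrium, and later work handled linear and low-degree deviations [11, 25]. For unrestricted deviations, the best general algorithms take time exponential in $1/\epsilon$ [10, 20].

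Recently, Anagnostides et al. [2] proved that computing an approximate CE of a concave game is PPAD-hard, by a black-box reduction, and concluded that CE is as hard as NE. Their theorem concerns equilibria whose support obeys a prescribed bound, and the error it tolerates shrinks as that bound grows. A support bound is natural if the equilibrium must be listed. It is not part of the solution concept, since a mediator only has to draw one profile. This leaves the following question: *is correlated equilibrium itself as hard as Nash equilibrium?*

**Original contributions.** We answer this question in the negative, in the black-box model customarily used to separate search problems [4]. Consider an algorithm that tries to solve End-of-Potential-Line, a CLS-complete problem, on vertices of $O(n)$ bits. It may adaptively construct smooth concave games from the instance, and it receives an $\epsilon$-CE of each one as a complete probability distribution.

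We show that these equilibria can be selected so that the algorithm fails (Theorem 2). This remains true when the number of calls, the size of the games and $1/\epsilon$ are all as large as $2^{c_0n}$, for a constant $c_0>0$. By contrast, one approximate NE of one two-player game solves the problem. In particular, no black-box argument can remove the support bound from [2] at inverse-polynomial error.

The separation rests on a positive result (Theorem 1). On random instances made of many parallel paths, *every* game has an approximate CE that depends only on a short initial portion of the paths. For the games of [2] built on these instances, a CE takes polynomially many queries, while a CE of the prescribed polynomial support takes exponentially many (Corollary 2).

These are unconditional statements about queries. They do not give a polynomial-time algorithm for explicit game trees. They also do not cover non-black-box reductions, or errors below $2^{-c_0n}$.

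**Related work.** The closest work is [2], together with its predecessor [1] and the results of Cheval et al. [9] on extensive-form games. Appendix A summarizes them.

Our proof borrows several ideas. Neutralizing a fixed deviation by a product distribution and then applying the minimax theorem goes back to Hart and Schmeidler [17]. Obtaining that distribution by iterating the deviation is the *expected fixed point* technique of [25], used for concave games in [1]. Our information-theoretic estimates are in the spirit of statistical-query lower bounds for planted problems [14] and of subsampling in adaptive data analysis [6]. Separations by means of a specially designed solver are familiar from cryptography [23], as are solvers with random thresholds [5]. The new ingredients are the decomposition of Section 5 and its use to select equilibria.

## 2 Preliminaries

### 2.1 Concave games and correlated equilibria

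In a *concave game*, each player $i$ chooses $x_i$ from a compact convex set $X_i$. Her utility $u_i:\prod_j X_j\to[0,1]$ is continuous, and concave in $x_i$. Every such game has an NE [21]. Extensive-form games with perfect recall are a special case, with $X_i$ the sequence-form polytope. All distributions over profiles in this paper have finite support.

**Definition 1 (Correlated equilibrium).** A distribution $\mu$ over profiles is an $\epsilon$-CE if, for every player $i$ and every map $\phi_i:X_i\to X_i$,
$$\mathbb E_{x\sim\mu}\big[u_i(\phi_i(x_i),x_{-i})-u_i(x)\big]\le\epsilon .$$

When the gradients $g_i=\nabla_{x_i}u_i$ exist, we define
$$\operatorname{gap}(\mu):=\sum_i\max_{\phi_i}\ \mathbb E_{x\sim\mu}\langle g_i(x),\phi_i(x_i)-x_i\rangle .$$
Each summand is nonnegative and, by concavity, bounds that player's gain. Hence $\mu$ is a $\operatorname{gap}(\mu)$-CE.

### 2.2 Search problems on bundles of paths

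An instance of End-of-Line is a directed graph of disjoint paths and cycles, with one known source. The task is to find a sink or another source. End-of-Potential-Line [13] adds a potential that should increase along edges, and also accepts an edge where it does not. The first problem is complete for PPAD. The second is complete for $\mathrm{CLS}=\mathrm{PPAD}\cap\mathrm{PLS}$ [12, 15]. A *query* at a vertex returns its in-neighbor and out-neighbor, if any.

**Bundles.** Let $L=2^n$, $W=2^{5n}$ and $1\le m<2^n$. A vertex is a triple consisting of a *side* in $\{+,-\}$, a *height* in $\{0,\dots,L\}$ and a *name* in $\{0,\dots,W-1\}$. A *strand* is a path on one side that visits the heights $0,\dots,L$ in order.

An *$m$-bundle* $B$ consists of $m+1$ strands on side $+$ and $m$ strands on side $-$, all vertex-disjoint. At height $0$, their names are $0,\dots,m$ and $1,\dots,m$, respectively. Edges point upward on side $+$ and downward on side $-$. There is also an edge from $(-,0,a)$ to $(+,0,a)$ for each $1\le a\le m$.

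Vertices on strands are *occupied*, and occupied vertices of height $L$ are *ends*. We write $B_{\le r}$ for the subgraph of heights at most $r$. *Level* $\ell$ consists of the edges between heights $\ell-1$ and $\ell$.

A bundle is an instance of End-of-Line with known source $(+,0,0)$, and its solutions are the ends. Give height $\ell$ the potential $L-\ell$ on side $-$ and $L+1+\ell$ on side $+$. After prepending a fixed public path, so that the source has potential $0$, we obtain an instance of End-of-Potential-Line with the same solutions.

Unless stated otherwise, a random bundle is uniform. Let $\zeta:=2^{-4n}$, so that $(m+1)/W\le\zeta$. The first lemma says that queries cannot skip ahead.

**Lemma 1.** *Cut each strand of a random bundle at a fixed height, possibly $L$. Consider a procedure that has no information about the names above height $k$ and makes $q$ queries to the resulting graph. It queries an occupied vertex of height at least $k+q$ with probability at most $q\zeta$.*

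## 3 Oracle games and equilibrium oracles

A black-box reduction builds games that consult the instance only through queries.

**Definition 2 (Oracle game).** An *oracle game of size $q$* has at most $q$ players, with fixed compact convex strategy sets inside the Euclidean unit ball of $\mathbb R^q$. It assigns to each instance $B$ a concave game $(u_i^B)_i$ such that:

1. the gradient $g_i^B(x)=\nabla_{x_i}u_i^B(x)$ has norm at most $1$ and is $1$-Lipschitz in $x_i$;
2. for each $x$, a deterministic procedure computes $g^B(x)=(g_i^B(x))_i$ with at most $q$ queries.

Polynomial bounds on diameters, utilities and smoothness reduce to this normalization by rescaling, at a polynomial cost in $\epsilon$. We assume that games have finite descriptions, so there are countably many.

We also run the gradient procedure on subgraphs $F$ of bundles. We call this *the run of $x$ on $F$* and denote its output by $g^F(x)$. If the answers are inconsistent with every bundle, the output is zero. We write $\operatorname{gap}^F$ for the gap computed from these vectors. For any two such graphs,
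$$|\operatorname{gap}^F(\mu)-\operatorname{gap}^{F'}(\mu)|\le 4q\Pr_{x\sim\mu}\big[g^F(x)\ne g^{F'}(x)\big].\tag{1}$$

**Definition 3 (Black-box reduction to CE).** An *equilibrium oracle* with parameter $Q$ is a function assigning a $(1/Q)$-CE to each pair of an instance and an oracle game of size $Q$. An algorithm with *budget* $Q$ makes at most $Q$ adaptive requests. Each request is either a query or an oracle game of size $Q$. For a game, the algorithm receives the entire distribution selected by the oracle. It is a *black-box reduction* if it finds a solution with probability at least $2/3$, for every instance and every equilibrium oracle.

The algorithm may be randomized, and its computation is unrestricted. In particular, it can sample from the equilibria, condition them, and compute their marginals exactly.

## 4 Beliefs and relationships with correlated equilibrium

Fix an oracle game of size $q$ and a target error $\beta\in(0,1)$. Set
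$$\lambda=\frac1{\lceil120q/\beta\rceil},\qquad T=\lambda^{-2},\qquad s=q\ln\frac3\lambda,\qquad \rho=\frac{\lambda^2}{(qT)^2(s+1)} .$$
For each player, fix a point $x_i^0\in X_i$ and a $\lambda$-net $N_i\subseteq X_i$ with $|N_i|\le(3/\lambda)^q=e^s$. Let $Y_i$ be the finite set of points reachable from $x_i^0$ by fewer than $T$ steps of the form $y\mapsto(1-\lambda)y+\lambda z$, with $z\in N_i$.

By duality, we will have to defeat a family of deviations $\phi_i^B:Y_i\to X_i$. These may depend arbitrarily on the whole bundle, including its ends. We fix such a family throughout Sections 4 and 5.

A *belief* $\mathcal D$ is a distribution over bundles. The following process lets each player follow her deviation, averaged over a belief.

> **Algorithm 1.** $\mathrm{Walk}(\mathcal D)$
>
> Independently for each player $i$:
> 1. For $t=0,\dots,T-1$, draw a fresh $B\sim\mathcal D$. Let $z$ be the point of $N_i$ nearest to $\phi_i^B(x_i^t)$, with ties broken by a fixed rule. Set $x_i^{t+1}=(1-\lambda)x_i^t+\lambda z$.
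> 2. Output $x_i=x_i^t$ for a uniform $t\in\{0,\dots,T-1\}$.

The walk neutralizes the deviations whenever the belief is nearly certain about the gradients at its output.

**Lemma 2.** *Let $x\sim\mathrm{Walk}(\mathcal D)$ and $B,B'\sim\mathcal D$ be independent. Then*
$$\mathbb E\sum_i\langle g_i^B(x),\phi_i^B(x_i)-x_i\rangle\le4q\lambda+4q\Pr\big[g^B(x)\ne g^{B'}(x)\big].$$

The walk extracts only a few bits from each of a few draws, so it cannot perceive certain changes of belief. Below, $I(\cdot\,;\cdot)$ is mutual information and $\mathrm{KL}$ is relative entropy, both in nats, and $\mathrm{TV}$ is total variation distance.

**Definition 4 (Hidden variable).** A random variable $\Xi$, jointly distributed with a bundle $B$, is *hidden* if $I(\psi(B);\Xi)\le\rho(s+1)$ for every function $\psi$ with at most $e^s$ values.

**Lemma 3.** *Let $\mathcal D$ be the law of $B$, and let $\mathcal D_\Xi$ be its law given a hidden variable $\Xi$. Then*
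$$\mathbb E_\Xi\,\mathrm{TV}\big(\mathrm{Walk}(\mathcal D),\mathrm{Walk}(\mathcal D_\Xi)\big)\le\lambda .$$

We certify that variables are hidden with a form of Shearer's inequality (see [18]).

**Lemma 4.** *Suppose that the law of $Z=(Z_1,\dots,Z_M)$ has relative entropy at most $1$ with respect to a product distribution, and that $Y$ takes at most $e^s$ values. Let $\Pi$ be independent of $(Y,Z)$. Suppose that $\Pi$ determines a set $S\subseteq[M]$ with $\Pr[j\in S]\le\rho$ for every $j$. Then $I(Y;\Pi,Z_S)\le\rho(s+1)$.*

## 5 Forest decomposition of a random bundle

We now write the law of a random bundle as a mixture of beliefs for which the bound of Lemma 2 is small. The obvious choice is to condition on $B_{\le R}$ for some $R$. This can fail, because the deviations may lead the walk to height $R$, where the belief stops being certain. We therefore let knowledge of the bundle fade gradually, and we conceal the places where it ends among a much larger number of random splices.

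Set
$$\delta=\lambda/q,\qquad\eta=\delta\rho/4,\qquad h=\min\{k\in\mathbb N:(1-\eta)^k\le\rho^2\}.$$
Note that $h>q$. We assume
$$m\ge\frac{96h}{\eta\rho^7},\qquad r+3h<L.\tag{2}$$
Both $h$ and the lower bound on $m$ are polynomial in $q/\beta$. Moreover, $q\zeta\le q/m\le\lambda$. In this section $B_{\le r}$ is fixed, and all bundles extend it.

**Random forests.** Draw a uniform bundle and cut its strands independently, as follows. Starting at height $r$, a strand stops with probability $\eta$ at each height it reaches. It stops at height $r+3h$ in any case. Delete everything above the stopping heights. We call the remaining graph $F$ a *random forest*, and the top vertices of its strands *tips*.

> **Algorithm 2.** Sampling from the belief $\mathcal D_F$
> 1. Extend $F$ to a uniformly random bundle.
> 2. In each level $\ell$ with $r<\ell\le r+3h$, mark:
>    - every edge whose lower endpoint is a tip;
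>    - each edge of $F$, independently with probability $\delta$ (the *edge coins*);
>    - all edges of the level, with probability $\delta$ (the *level coin*).
> 3. In each level and on each side, delete the marked edges. Join their lower endpoints to their upper endpoints by a uniformly random matching.

These beliefs average to the uniform law, and they carry no information about what lies above height $r+3h$.

**Lemma 5.** *Let $F$ be a random forest and let $B\sim\mathcal D_F$. Then $B$ is uniform among the extensions of $B_{\le r}$. Moreover, $F$ and $B$ are conditionally independent given $B_{\le r+3h}$.*

The next lemma is the core of the paper. The walk does not find the boundary of its own belief, whatever the deviations are.

**Lemma 6.** *Let $F$ be a random forest and let $x\sim\mathrm{Walk}(\mathcal D_F)$. The run of $x$ on $F$ queries a tip with probability at most $9\lambda$.*

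**Lemma 7.** *Let $F$ be a random forest. Given $F$, draw $x\sim\mathrm{Walk}(\mathcal D_F)$ and $B\sim\mathcal D_F$ independently. Then $\Pr[g^B(x)\ne g^F(x)]\le14\lambda$.*

## 6 Locality of correlated equilibria

Lemmas 2, 5 and 7, together with the minimax theorem, give the following.

**Theorem 1 (Locality).** *There is an absolute constant $C_0$ with the following property. Consider any oracle game of size $q$, any $\beta\in(0,1)$, and integers $m,H\ge(2q/\beta)^{C_0}$ with $m<2^n$. For every $r$ with $r+H<L$, there is a map from $B_{\le r+H}$ to distributions $\mu$ over profiles such that, for a random $m$-bundle $B$ and every value of $B_{\le r}$,*
$$\mathbb E\big[\operatorname{gap}^B(\mu)\ \big|\ B_{\le r}\big]\le\beta .$$

An equilibrium oracle must be correct on every instance, and it does not know how far the algorithm has already explored. Ours tries local equilibria of increasing radius and returns the first one that passes a test with a random threshold. This yields our main result.

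**Theorem 2 (Separation).** *There is a constant $c_0>0$ with the following property. For all integers $n$ and $Q$ with $2\le Q\le2^{c_0n}$, there are $m=Q^{O(1)}$ and a distribution over equilibrium oracles such that every algorithm with budget $Q$ finds an end of a random $m$-bundle with probability at most $3/Q$.*

**Corollary 1.** *Every black-box reduction to approximate CE from End-of-Potential-Line, or from End-of-Line, on $n$-bit vertices has budget $2^{\Omega(n)}$. Hence approximate CE is not hard for CLS, PLS or PPAD under black-box reductions. Nor is there a black-box reduction of polynomial budget from approximate NE, even for two-player games with utilities quadratic in each player's own strategy.*

Since an approximate NE is an approximate CE, the reduction in the other direction is immediate. The effect of the support bound can also be seen within a single family of games.

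**Corollary 2.** *For every $C\ge1$, there are $c>0$ and a two-player game on $[0,1]^d\times[0,1]^d$, defined by queries to a random $m$-bundle with $d,m=\operatorname{poly}(n)$, for which the following hold.*

1. *A $d^{-c}$-CE can be determined with probability $0.99$ from $\operatorname{poly}(n)$ queries to the bundle.*
2. *Finding a $d^{-c}$-CE supported on at most $d^C$ profiles, with constant probability, requires $2^{\Omega(n)}$ queries.*

**Example.** Three natural deviations illustrate Algorithm 2. This discussion is not used in the proofs.

- *Move toward the encoding of an end of $B$.* The ends are redrawn at every step of the walk, so they are unrelated to the bundle in which the outcome is evaluated.
- *Move along a known strand.* This makes progress only until a splice diverts it. Splices are far more frequent than tips.
- *Move to the occupied vertex with the smallest name at height $r+3h$.* Very few strands of $F$ reach that height, so this vertex is almost never in $F$.

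The argument does not apply to NE because Lemma 2 has no counterpart there. Neutralizing a deviation with a single profile means computing a fixed point, which can take exponentially many steps. Lemma 3 is useful only because the walk is short.

## Broader Impact

This work is theoretical. It bears on how hardness results for mediated interaction should be read. Listing a short correlated equilibrium and implementing an arbitrary one are different tasks, and in the black-box model only the first is as hard as Nash equilibrium. Whether the same distinction holds for exact equilibria is left open.

## A Computation of correlated equilibria

Swap-regret minimization gives a polynomial-time approximation scheme for CE in extensive-form and concave games [10, 20]. Against an adversary, inverse-polynomial average swap regret requires exponentially many rounds [1]. Cheval et al. [9] place exact normal-form CE of extensive-form games in PPAD, and prove PPAD-hardness under specific quadratic support bounds.

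The following two results are used only in the corollaries. In this appendix, norms are Euclidean and normalized by the dimension.

**Fact 1** [22]. An End-of-Line instance on $O(n)$-bit vertices can be turned into an $O(1)$-Lipschitz self-map $f$ of $[0,1]^{O(n)}$, each value of which takes $\operatorname{poly}(n)$ queries. For some constant $\epsilon_0>0$, every point $x$ with $\|f(x)-x\|\le\epsilon_0$ yields a solution with $\operatorname{poly}(n)$ further queries.

**Fact 2** [2, the reduction behind Main Theorems 2 and 3]. For every $C\ge1$ there is $c>0$ such that such a map $f$ can be turned into a two-player game on $[0,1]^d\times[0,1]^d$, with $d=\operatorname{poly}(n)$ and utilities $-\|x-y\|^2$ and $-\|y-\tilde f(x)\|^2$. Each value of $\tilde f$ takes $\operatorname{poly}(n)$ evaluations of $f$. Every $d^{-c}$-CE supported on at most $d^C$ profiles yields an $\epsilon_0$-approximate fixed point of $f$.

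## B Omitted proofs

### B.1 Proof for Section 2

**Proof of Lemma 1.** In a uniform bundle, the names at different heights are independent. Consider a modified run in which the $t$-th query is answered "no neighbors" whenever its height is at least $k+t$. By induction, the $t$-th query of this run depends only on heights at most $k+t-1$. If its height is at least $k+t$, it is therefore occupied with probability at most $\zeta$.

Except with probability $q\zeta$, none of these queries is occupied. In that case the modified run is the true run, and every occupied vertex it queries has height below $k+q$. ∎

### B.2 Proofs for Section 4

**Proof of Lemma 2.** Let $\bar\phi_i=\mathbb E_{B\sim\mathcal D}\,\phi_i^B$. Fix $B'$ and $x_{-i}$, which are independent of the walk of player $i$. Write $u=u_i^{B'}(\cdot,x_{-i})$.

Each step has length at most $2\lambda$, so smoothness gives
$$u(x_i^{t+1})-u(x_i^t)\ge\lambda\langle\nabla u(x_i^t),z-x_i^t\rangle-2\lambda^2 .$$
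Given $x_i^t$, the mean of $z$ is within $\lambda$ of $\bar\phi_i(x_i^t)$. Hence
$$\mathbb E\big[u(x_i^{t+1})-u(x_i^t)\big]\ge\lambda\,\mathbb E\langle\nabla u(x_i^t),\bar\phi_i(x_i^t)-x_i^t\rangle-3\lambda^2 .$$
The left-hand sides sum over $t$ to at most $1$. Dividing the sum by $\lambda T$ gives
$$\mathbb E\langle\nabla u(x_i),\bar\phi_i(x_i)-x_i\rangle\le\frac1{\lambda T}+3\lambda=4\lambda .$$
Since $B$ is independent of $(x,B')$, it follows that
$$\mathbb E\sum_i\langle g_i^{B'}(x),\phi_i^B(x_i)-x_i\rangle\le4q\lambda .$$
Replacing $g^{B'}$ by $g^B$ changes the sum by at most $4q$, and only when $g^B(x)\ne g^{B'}(x)$. ∎

**Proof of Lemma 3.** The walk makes at most $qT$ draws. It uses each draw $B$ only through a value $\psi(B)$, where $\psi$ has at most $e^s$ values and is determined by the earlier values.

Couple the two walks optimally, draw by draw, until they first differ. The probability that they ever differ is at most
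$$\sum_{\text{draws}}\mathbb E_\psi\,\mathrm{TV}\big(\psi(\mathcal D),\psi(\mathcal D_\Xi)\big),$$
where $\psi$ is distributed as in $\mathrm{Walk}(\mathcal D)$. That distribution does not depend on $\Xi$. For each fixed $\psi$, the inequalities of Pinsker and Jensen give
$$\mathbb E_\Xi\,\mathrm{TV}\big(\psi(\mathcal D),\psi(\mathcal D_\Xi)\big)\le\sqrt{I(\psi(B);\Xi)}\le\sqrt{\rho(s+1)}=\frac\lambda{qT}.$$
Summing over the draws proves the claim. ∎

**Proof of Lemma 4.** Let $U=\prod_jU_j$ be the product distribution. For any law $P$ of $Z$, put
$$d_j=\mathbb E_P\,\mathrm{KL}\big(P(Z_j\in\cdot\mid Z_{<j})\,\|\,U_j\big).$$
The chain rule gives $\sum_jd_j=\mathrm{KL}(P\|U)$. For a fixed set $S$, the chain rule for $Z_S$ conditions on fewer coordinates. By convexity, $\mathrm{KL}(P_S\|U_S)\le\sum_{j\in S}d_j$. Thus
$$\mathbb E_S\,\mathrm{KL}(P_S\|U_S)\le\rho\,\mathrm{KL}(P\|U).$$

Apply this to the law of $Z$ given $Y$, and average over $Y$. The right-hand side becomes
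$$\rho\big(I(Y;Z)+\mathrm{KL}(\operatorname{law}(Z)\|U)\big)\le\rho(s+1).$$
The left-hand side is at least the average of $I(Y;Z_S)$ over $S$. By the independence of $\Pi$, this average equals $I(Y;\Pi,Z_S)$. ∎

### B.3 Proofs for Section 5

**Proof of Lemma 5.** Given $F$, the bundle from which it was cut is a uniform extension of $F$. We may therefore use that bundle in Step 1 of Algorithm 2.

Index strands by their vertices of height $0$. Let $a(j,\ell)$ be the name of strand $j$ at height $\ell$ in that bundle, and let $e_j$ be its stopping height. Step 3 joins strand $j$ at height $\ell-1$ to strand $\sigma_\ell(j)$ at height $\ell$. Here $\sigma_\ell$ is a side-preserving permutation that fixes every strand whose edge is unmarked. Put $w_\ell=\sigma_\ell\circ\dots\circ\sigma_1$. Then strand $j$ of $B$ has the name
$$b(j,\ell)=a(w_\ell(j),\ell)\tag{3}$$
at height $\ell$, and this vertex lies in $F$ exactly when
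$$\ell\le e_{w_\ell(j)}.\tag{4}$$

Let the *pattern* $\Pi$ consist of the stopping heights, the coins and the permutations. It is generated independently of the names $a$. For each fixed pattern, (3) is a bijection on the extensions of $B_{\le r}$. Hence $B$ is uniform and independent of $\Pi$.

Finally, $F$ is determined by $\Pi$ and the names $b(j,\ell)$ satisfying (4). All of these have $\ell\le r+3h$, which gives the conditional independence. ∎

**Proof of Lemma 6.** We treat separately the tips below height $r+3h$ and those at that height.

***Case 1: tips below height $r+3h$.*** We show that the walk cannot distinguish these tips from random vertices of $F$.

*Step 1: false tips.* Fix $F$. Inspect each edge coin independently with probability $\rho$, and let $J$ be the set of edges whose coin is inspected and says "mark". Each edge of $F$ above height $r$ belongs to $J$ independently with probability $\delta\rho=4\eta$. Lemma 4, applied to the edge coins, shows that $J$ is hidden under $\mathcal D_F$. Write $\mathcal D_{F,J}$ for the belief conditioned on $J$.

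Let $F'$ be obtained from $F$ by deleting the edges of $J$ and keeping all vertices. A *loose end* is a vertex of $F'$ with height in $[r,r+3h)$ and no edge above it. A loose end is either a tip or the lower endpoint of an edge of $J$. In the second case we call it *false*. An *orphan* is a vertex of $F'$ above height $r$ with no edge below it. The orphans are exactly the upper endpoints of the edges of $J$.

*Step 2: $\mathcal D_{F,J}$ depends only on $F'$.* Under this belief, the edge above every loose end is marked. Deleting these edges from the extension of $F$ leaves $F'$ together with fresh paths.

The fresh paths either continue the tips of height $r+3h$ or start just above a lower tip. The number that start at a given side and height is the number of loose ends just below, minus the number of orphans at that height. Their names are uniform subject to disjointness. Thus the law of the remaining graph is determined by $F'$.

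The edges of $F'$ above height $r$ have independent coins with a common conditional bias, and the level coins are unaffected. The rematching depends only on the sets of endpoints of marked edges. This proves the claim.

*Step 3: most loose ends are false.* Given $F'$, a compatible pair $(F,J)$ is specified by an injection from orphans to loose ends in each level and on each side. All these pairs are equally likely. Indeed, the probability of $(F,J)$ depends only on the numbers of vertices and of $J$-edges on each side and at each height. Hence a given loose end is false with conditional probability equal to the fraction of false loose ends on its side and height. This fraction is determined by $F'$.

Call $F'$ *balanced* if, on each side and at each height in $[r,r+3h)$, there are at least as many false loose ends as tips. Fix a side and such a height. A strand reaches that height with probability
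$$p\ge(1-\eta)^{3h}\ge\rho^6/8 .$$
It contributes a false loose end there with probability $4p\eta(1-\eta)\ge3p\eta$, and a tip with probability $p\eta$. The difference of these two indicators has mean at least $2p\eta$ and second moment at most $5p\eta$.

Strands are independent. By Chebyshev's inequality, tips outnumber false loose ends with probability at most $2/(mp\eta)$. A union bound over the $6h$ choices of side and height, together with (2), gives
$$\Pr[F'\text{ is not balanced}]\le\frac{96h}{m\eta\rho^6}\le\rho .$$

*Step 4: comparison.* Consider two laws of $(F,J,x)$. Under $\mathbb P$, we draw $x\sim\mathrm{Walk}(\mathcal D_F)$, independently of $J$ given $F$. Under $\mathbb P'$, we draw $x\sim\mathrm{Walk}(\mathcal D_{F,J})$. By Lemma 3, these laws are within total variation $\lambda$. Define three events:

- $E_1$: the run of $x$ on $F$ queries a tip below height $r+3h$;
- $E_2$: the run of $x$ on $F$ queries an endpoint of an edge of $J$;
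- $E_3$: the run of $x$ on $F'$ queries a loose end.

The runs on $F$ and $F'$ agree up to and including the first query at an endpoint of $J$. Thus $E_2$ may equally be defined on $F'$, and $E_1\subseteq E_2\cup E_3$.

Under $\mathbb P$, the run on $F$ is independent of $J$ given $F$. It meets at most $2q$ edges, so $\mathbb P[E_2]\le2q\delta\rho=2\lambda\rho$.

Under $\mathbb P'$, Step 2 shows that $x$ is independent of $(F,J)$ given $F'$. Fix a balanced $F'$ and an $x$ for which $E_3$ holds. By Step 3, the first loose end queried is false with probability at least $1/2$, and then $E_2$ holds. Therefore $\mathbb P'[E_3]\le2\mathbb P'[E_2]+\rho$. Combining these bounds,
$$\mathbb P[E_1]\le\lambda+3\mathbb P'[E_2]+\rho\le4\lambda+6\lambda\rho+\rho\le5\lambda .$$

***Case 2: tips at height $r+3h$.*** We show that the walk is nearly independent of the upper part of $F$.

*Step 1: cutting a whole level.* Inspect each level coin in $(r+h,r+2h]$ independently with probability $\rho$. Let $K$ be the set of levels whose coin is inspected and says "mark". Then $K$ is independent of $F$, and by Lemma 4 it is hidden under $\mathcal D_F$. By Lemma 3, at a cost of $\lambda$ we may draw $x$ from $\mathrm{Walk}(\mathcal D_{F,K})$, where $\mathcal D_{F,K}$ is the belief conditioned on $K$.

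The set $K$ is empty with probability $(1-4\eta)^h\le\rho$. On each side, the expected fraction of strands of $F$ that reach height $r+h$ is at most $\rho^2$. By Markov's inequality, both fractions are at most $\rho$ except with probability $2\rho$.

Outside these exceptional events, let $k=\min K$. From now on, condition on $K$ and $F_{\le k-1}$. Let $\mathcal D'$ be the resulting law of $B$. Conditioning $\mathcal D'$ further on $F$ gives $\mathcal D_{F,K}$.

*Step 2: $F$ is hidden under $\mathcal D'$.* Algorithm 2 produces $B_{\le k-1}$ from $F_{\le k-1}$ alone. Thus $B_{\le k-1}$ is now independent of $F$, and for every $\psi$,
$$I(\psi(B);F)\le I(\psi(B);F\mid B_{\le k-1}).$$

Condition on $B_{\le k-1}$ as well, and use the notation of the proof of Lemma 5. Let $Z=(b(j,\ell))_{j,\ \ell\ge k}$. Everything conditioned on is determined by the pattern, the inspections and $B_{\le k-1}$. Hence $Z$ remains independent of $\Pi$, and it is uniform subject to distinctness on each side and at each height. Independent uniform names violate distinctness with probability at most $L(m+1)^2/W\le1/2$. So $Z$ has relative entropy at most $\ln2$ with respect to a product distribution. The value $\psi(B)$ is a function of $Z$.

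Let $S$ be the set of positions $(j,\ell)$ with $\ell\ge k$ that satisfy (4). Then $F$ is a function of $(\Pi,Z_S)$. Since level $k$ is fully marked, $\sigma_k$ is a uniform side-preserving permutation. It is independent of the rest of the pattern and of the conditioning. For $\ell\ge k$, the strand $w_\ell(j)$ is therefore uniform on its side, given the stopping heights. At most a $\rho$ fraction of those strands reach height $\ell$, so $\Pr[(j,\ell)\in S]\le\rho$. Lemma 4 now shows that $F$ is hidden.

*Step 3: conclusion.* By Lemma 3, at a further cost of $\lambda$ we may draw $x$ from $\mathrm{Walk}(\mathcal D')$. Then $x$ carries no information about the names of $F$ above height $k-1$. We have $r+3h\ge k+h>k+q$. Conditioning on the stopping heights and applying Lemma 1, the run of $x$ on $F$ queries a tip of height $r+3h$ with probability at most $q\zeta$.

The total for this case is $2\lambda+3\rho+q\zeta\le4\lambda$. Adding the two cases proves the lemma. ∎

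**Proof of Lemma 7.** Fix $F$ and $x$ such that the run of $x$ on $F$ queries no tip.

If a queried vertex belongs to $F$, then its at most two incident edges in the extension of $F$ also belong to $F$. Each is marked with probability at most $2\delta$. If a queried vertex does not belong to $F$, it is occupied in $B$ with probability at most $\zeta$.

Except with probability $4q\delta+q\zeta\le5\lambda$, none of these events occurs, and $B$ answers every query as $F$ does. Lemma 6 contributes the remaining $9\lambda$. ∎

### B.4 Proofs for Section 6

**Proof of Theorem 1.** Choose $C_0$ so that the hypotheses imply (2) and $3h\le H$. Fix $B_{\le r}$.

Let $\mu$ range over maps from $B_{\le r+3h}$ to distributions on $\prod_iY_i$. Let $\phi$ range over families of maps $\phi_i^B:Y_i\to X_i$. Both sets are compact, convex and finite-dimensional. The function
$$\Gamma(\mu,\phi)=\mathbb E_B\ \mathbb E_{x\sim\mu(B_{\le r+3h})}\sum_i\langle g_i^B(x),\phi_i^B(x_i)-x_i\rangle$$
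is affine in each argument, and $\max_\phi\Gamma(\mu,\phi)=\mathbb E_B\operatorname{gap}^B(\mu(B_{\le r+3h}))$. By the minimax theorem, it suffices to find, for each $\phi$, some $\mu$ with $\Gamma(\mu,\phi)\le\beta$.

Given $\phi$, draw a random forest $F$. Given $F$, draw $x\sim\mathrm{Walk}(\mathcal D_F)$ and $B,B'\sim\mathcal D_F$ independently. By Lemma 5, $B$ is uniform, and the law of $x$ given $B$ depends only on $B_{\le r+3h}$. Let $\mu$ be this conditional law.

Lemma 7, applied to $B$ and to $B'$, gives $\Pr[g^B(x)\ne g^{B'}(x)]\le28\lambda$. Applying Lemma 2 to each $\mathcal D_F$ and averaging over $F$, we obtain
$$\Gamma(\mu,\phi)\le4q\lambda+112q\lambda\le\beta .\qquad∎$$

**Proof of Theorem 2.** Put
$$\epsilon=1/Q,\qquad\beta=Q^{-3},\qquad m=H=\lceil(2Q^4)^{C_0}\rceil,\qquad r_t=t(H+Q).$$
For $c_0$ small enough, we have $m<2^n$, $r_Q<L$ and $10Q^6\zeta\le1$.

*The oracle.* For a game $G$ and $1\le t\le Q$, let $\mu_t^G$ be the distribution given by Theorem 1 with $r=r_{t-1}$. It is determined by $G$ and $B_{\le r_t-Q}$. Independently for each game, draw a threshold $\theta_G$ uniformly from $[\epsilon/2,\epsilon]$.

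The oracle returns $\mu_t^G$ for the least $t$ with $\operatorname{gap}^B(\mu_t^G)\le\theta_G$. If there is no such $t$, or if the instance is not an $m$-bundle, it returns a fixed NE of the game. For every choice of thresholds, this is a valid equilibrium oracle.

*An ideal execution.* Fix the coins of the algorithm. We may assume that it never requests the same game twice. In the ideal execution, the $t$-th request is answered using only $B_{\le r_t}$ and the thresholds:

- A query is answered according to the graph $B_{\le r_t}$.
- A game $G$ is answered with $\mu_k^G$ for the least $k<t$ such that $\operatorname{gap}^{B_{\le r_t}}(\mu_k^G)\le\theta_G$. If there is no such $k$, the answer is $\mu_t^G$.

The $t$-th ideal request is determined by $B_{\le r_{t-1}}$ and the thresholds of earlier games. Given these, $B$ is a uniform extension of $B_{\le r_{t-1}}$. If the request is a game, its threshold is still uniform and independent of $B$. We bound the probability that the real answer to this request differs from the ideal one.

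*Queries.* The answers differ only if the vertex is occupied and has height at least $r_t$. This has probability at most $\zeta$.

*Games.* The answers differ only if one of two events occurs.

The first is that $\operatorname{gap}^B(\mu_t^G)>\epsilon/2$. By Theorem 1 and Markov's inequality, this has probability at most $2\beta/\epsilon=2/Q^2$.

The second is that, for some $k<t$, the threshold lies between $\operatorname{gap}^B(\mu_k^G)$ and $\operatorname{gap}^{B_{\le r_t}}(\mu_k^G)$. A profile drawn from $\mu_k^G$ carries no information about names above height $r_t-Q$. By Lemma 1, its runs on $B$ and on $B_{\le r_t}$ agree except with probability $Q\zeta$. By (1), the two gaps differ by at most $4Q^2\zeta$ in expectation. The threshold has density $2Q$, so it lies between them with probability at most $8Q^3\zeta$ for each $k$.

*Conclusion.* If no answer differs, the real and ideal executions coincide. The ideal output is independent of the names at height $L$, so it is an end with probability at most $\zeta$. The success probability is therefore at most
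$$\frac2Q+8Q^5\zeta+(Q+1)\zeta\le\frac3Q .\qquad∎$$

**Proof of Corollary 1.** Bundles are instances of both problems, their vertices have $O(n)$ bits, and their solutions are the ends. A reduction must succeed with probability $2/3$ for every instance and every oracle. Taking $Q=\lfloor2^{c_0n}\rfloor\ge5$ in Theorem 2 excludes every budget up to $Q$. End-of-Potential-Line lies in each of CLS, PLS and PPAD by black-box reductions, which gives the second claim.

For the last claim, take $f$ from Fact 1 and consider the game with utilities $-\|x-y\|^2$ and $-\|y-f(x)\|^2$. In an $\epsilon$-NE we have $\|f(x)-x\|\le2\sqrt\epsilon$, so a sufficiently small constant $\epsilon$ yields an end. A reduction from NE to CE would thus give one from End-of-Line. ∎

**Proof of Corollary 2.** Apply Facts 1 and 2 to the bundle. The resulting construction does not depend on $m$. After rescaling, it is an oracle game of size $\operatorname{poly}(n)$, and the error $d^{-c}$ becomes some $\epsilon\ge1/\operatorname{poly}(n)$.

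For the first claim, apply Theorem 1 with $r=0$, $\beta=\epsilon/100$ and $m=H=\operatorname{poly}(n)$. Following the strands from their known vertices of height $0$ reveals $B_{\le H}$ in $O(mH)$ queries. By Markov's inequality, the resulting distribution is an $\epsilon$-CE with probability at least $0.99$.

For the second claim, an equilibrium supported on at most $d^C$ profiles yields an end after $\operatorname{poly}(n)$ further queries. We may assume that this end is itself queried. By Lemma 1 with $k=0$, a procedure making at most $L$ queries in total does so with probability at most $L\zeta=2^{-3n}$. ∎
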